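\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\par\noindent\textbf{Proof }}{\hfill$\square$\par\medskip}
\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}\def\bN{\mathbb N}\def\bA{\mathbb A}
\def\bF{\mathbb F}\def\bE{\mathbb E}\def\Fb{\overline{\bF}_p}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cD{\mathcal D}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\fe{\mathfrak e}\def\ff{\mathfrak f}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fp{\mathfrak p}
\def\Spec{\operatorname{Spec}}\def\Sing{\operatorname{Sing}}
\def\gr{\operatorname{gr}}\def\ord{\operatorname{ord}}
\def\Fitt{\operatorname{Fitt}}\def\In{\operatorname{In}}

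\title{Idealistic presentation of the Hilbert-Samuel strata of arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

We prove that Hironaka's theorem on the idealistic presentation of the
Hilbert-Samuel function, known over a perfect field, also holds over $\bZ$,
in every dimension and codimension and at every prime.
{\it By an ambient scheme we mean a connected regular scheme which is flat and
of finite type over $\bZ$.}

A \emph{pair} $\bE=(\fa,b)$ on an ambient scheme $Z$ consists of a coherent
ideal $\fa$ and an integer $b\geq 1$. Its singular locus $\Sing(\bE)$ is the
closed set of points where $\fa$ has order at least $b$. If $Z'\to Z$ is the
blow-up in a regular center $D\subset\Sing(\bE)$, the transform of $\bE$ is
$((I_D\cO_{Z'})^{-b}\fa,\,b)$. For a closed subscheme $X\subset Z$ we write $H_X$
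for its Hilbert-Samuel function (see section 1), and $X(\nu)$ for the set of
points where $H_X$ has the value $\nu$.

\begin{theorem}\label{thm1} (Idealistic presentation)
Let $X\subsetneq Z$ be any closed subscheme of an ambient scheme, and let $\nu$
be a value of $H_X$ such that $X(\nu)$ is closed, for example a maximal value.
There is a pair $\bE=(\fa,b)$ on $Z$ with the following property. Let
\begin{equation}\label{seq}
Z=Z_0\longleftarrow Z_1\longleftarrow\cdots\longleftarrow Z_r
\end{equation}
be any sequence in which $Z_{i+1}\to Z_i$ is an open immersion or the blow-up in
a regular center $D_i\subset X_i(\nu)$, where $X_i$ is the strict transform of
$X$. Then the successive transforms $\bE_i$ of $\bE$ are defined, and
$$
\Sing(\bE_i)=X_i(\nu)\qquad\text{for } 0\leq i\leq r .
$$
The ideal $\fa$ has order exactly $b$ on $X(\nu)$ and is trivial elsewhere.
If $Z^*\to Z$ is a smooth morphism of ambient schemes of relative dimension $m$,
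the pull-back of $\bE$ has the same properties for $X\times_ZZ^*$ and $\nu^{(m)}$.
\end{theorem}

By the last assertion one may also insert projections $Z_i\times\bA^1\to Z_i$
into \eqref{seq}, as Hironaka does in his definition of an idealistic exponent.
The scheme $X$ need not be reduced or flat over $\bZ$, and $X(\nu)$ may have both
horizontal and vertical components.

Theorem \ref{thm1} is deduced from a statement in which no blow-ups occur.
An \emph{arc} through a closed point $x\in Z$ is a local homomorphism
$\gamma:\cO_{Z,x}\to O$ to a complete discrete valuation ring of characteristic
zero with algebraically closed residue field $k$. We write $v_\gamma$ for the
composite of $\gamma$ with the normalized valuation of $O$. Sending $t$ to a
uniformizer makes $O$ a quotient of $W(k)[[t]]$, so $\gamma$ has a graph in
$Z\times\Spec W(k)[[t]]$. Let $Q$ be the completed local ring of
$X\times \Spec W(k)[[t]]$ at the closed point of this graph, and let $\fm_a$ be
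generated by $t^a$ and the ideal of the graph. For $a\geq 1$ we call $(\gamma,a)$
\emph{admissible} if $x\in X(\nu)$ and
\begin{equation}\label{adm}
\ell(\fm_a^nQ/\fm_a^{n+1}Q)=a\cdot\nu^{(1)}(n)\qquad\text{for all }n\geq 0,
\end{equation}
where $\ell$ denotes length. This expresses normal flatness along the graph
truncated at order $a$. Every $(\gamma,0)$ is declared admissible.

\begin{theorem}\label{thm2} (Normal flatness along truncated arcs)
Under the assumptions of Theorem \ref{thm1} there is a pair $(\fa,b)$ on $Z$
such that, for all arcs $\gamma$ and all $a\geq 0$,
$$
(\gamma,a)\text{ is admissible}\quad\Longleftrightarrow\quad v_\gamma(\fa)\geq ab .
$$
If $(\fa',b')$ is a second such pair, then $\fa^{b'}$ and $\fa'^{\,b}$ have the
same integral closure.
\end{theorem}

Here are two consequences for the problem of resolution.

\begin{corollary}\label{cor1} (Reduction to hypersurfaces)
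In the situation of Theorem \ref{thm1}, every closed point of $X(\nu)$ has a
Zariski neighborhood $U\subset Z$ containing a hypersurface $Y$, of maximal
multiplicity $\mu$ say, such that for every sequence \eqref{seq} over $U$ the set
$X_i(\nu)$ is the locus of multiplicity $\mu$ of the strict transform of $Y$.
\end{corollary}

To see this we use a device of Cossart, Piltant and Schober \cite{CPS} (see also
\cite{Sch}, Remark 4.5). Choose local generators $f_1,\dots,f_m$ of $\fa$ with
$f_1$ of order $b$ at the given point. After adding $f_1$ to the generators of
larger order and shrinking $U$, every $f_j$ has order at most $b$ on $U$. This
bound is inherited by the transforms of the $f_j$. So we may take
$Y=V(f_1\cdots f_m)$ and $\mu=mb$.

\begin{corollary}\label{cor2} (Reduction to pairs)
Suppose that on the ambient schemes of dimension $d$ the singular locus of every
pair $(\fa,b)$, with $\fa$ of order at most $b$ everywhere, can be made empty by
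blow-ups in regular centers inside the successive singular loci. Then every
integral closed subscheme of an ambient scheme of dimension $d$ can be resolved
by permissible blow-ups with centers in its successive singular loci.
\end{corollary}

Indeed, Theorem \ref{thm1} then allows one to eliminate each maximal value of
$H_X$, and by \cite{CJS}, Theorem 5.17, finitely many such eliminations lead to a
regular scheme.

\bigbreak
The Hilbert-Samuel function became a tool for resolution through the work of
Bennett \cite{Be}, Hironaka \cite{H2} and Singh \cite{Si}. In 1977 Hironaka
\cite{H3} introduced idealistic exponents and showed that, over a perfect field,
they describe the Hilbert-Samuel strata locally for the \'etale topology. The
analytic case is treated in \cite{AHV}. Other constructions are due to Bierstone
and Milman \cite{BM} and to W{\l}odarczyk \cite{Wl}. Bravo, Garc\'ia-Escamilla and
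Villamayor \cite{BGV} obtained canonical representatives, and Villamayor
\cite{Vi} proved an analogue for the multiplicity. Theorem \ref{thm2} is a
relative of the description of Nash multiplicity sequences by Rees algebras over
a perfect field, due to Bravo, Encinas and Pascual-Escudero \cite{BEP}.

For a hypersurface the existence of a presentation is immediate. We know of no
earlier presentation for general subschemes in mixed characteristic, even
locally, and the known resolution theorems there take other routes. For surfaces,
Cossart, Jannsen and Saito \cite{CJS} work with standard bases, which are prepared
anew after each blow-up. For threefolds, Cossart and Piltant \cite{CP} reduce to
hypersurfaces by valuation theory, which does not yield a sequence of permissible
blow-ups. The recent papers \cite{CPS} and \cite{Sch} go in the direction opposite
to ours, from a pair to a scheme.

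\bigbreak
Over a field one obtains the pair from a standard basis $(f_1,\dots,f_m)$ in which
each $f_j$ has been divided by the preceding elements. The remainders are
characterized by the vanishing of certain derivatives, and such conditions survive
blow-ups. Over $\bZ$ one of the variables in the division may be the prime $p$,
and there is no derivation with respect to $p$. Expansion in $p$-adic digits is no
substitute. For example, $(2,\,y^2+z^2)$ is a standard basis at the point
$(2,y,z)$ of $\bA^2_\bZ$, and no term of its second element involves the prime
$2$. The stratum is the line $V(2,y+z)$, but $y^2+z^2=(y+z)^2-2yz$ has order one
at all other points of this line. First-order information in the direction of $p$
is provided by $p$-derivations, as in \cite{DGJ}, but we need information to
unbounded precision.

We therefore choose no basis adapted to the blow-ups. Following Hironaka's idea
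of testing a pair by auxiliary blow-ups (see \cite{H4}), we first reduce everything
to truncated arcs. Normal flatness along a truncated arc can be imposed one degree
at a time, by the vanishing of a Fitting ideal. To do this for all arcs at once we
need a family version of the surjection $W(k)[[t]]\to O$, and we take Fontaine's
map $W(S^\flat)\to S$ for a completed absolute integral closure $S$. The resulting
equations are not algebraic. However, they hold up to a bounded power of $p$ once
the corresponding conditions on the generic fiber have been imposed. This uses
resolution in characteristic zero \cite{H1} and a theorem of Bhatt and Lurie
\cite{Bh}. It allows us to replace the equations by algebraic approximations, and
these descend by taking minimal polynomials.

In section 1 we give several forms of admissibility, and in section 2 we follow
them through blow-ups. Section 3 contains two lemmas on base change. Sections 4
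and 5 prove Theorem \ref{thm2} for affine space, and section 6 completes the
proofs of both theorems.

\medbreak
{\it Conventions and scope:} Functions $\bN\to\bN$ are compared pointwise. The
ideal generated by a regular sequence may be the unit ideal. References to
\cite{CJS} use the numbering of the arXiv version. We do not treat arbitrary
excellent schemes, and we do not prove the hypothesis of Corollary \ref{cor2}.

\section{Hilbert-Samuel functions along truncated arcs}

For $H:\bN\to\bN$ put $H^{(1)}(n)=\sum_{i\leq n}H(i)$, and let $H^{(j)}$ be the
$j$-fold iterate. For a noetherian local ring $(A,\fm)$ put
$H_A(n)=\ell(\fm^n/\fm^{n+1})$. For $X$ of finite type over $\bZ$ we use Bennett's
normalization
$$
H_X(x)=H_{\cO_{X,x}}^{(\delta)},\qquad \delta=\dim\overline{\{x\}},
$$
and we put $H_X(x)=0$ at points of the ambient scheme outside $X$. We need the
following results of \cite{Be}, \cite{H2} and \cite{Si}; see also \cite{CJS},
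Lemma 1.37 and Theorems 1.33, 2.3 and 2.10, with their proofs.

\begin{theorem}\label{bennett}
(1) $H_X$ has finitely many values, and the sets $\{H_X\geq\mu\}$ are closed.

(2) If $A\to A'$ is a flat local homomorphism whose closed fiber is regular of
dimension $j$, then $H_{A'}=H_A^{(j)}$.

(3) Let $D\subset X$ be a regular closed subscheme on which $H_X$ is constant.
Then $X$ is normally flat along $D$. Let $x'$ be a closed point of the blow-up $X'$
of $X$ in $D$, lying over $x\in D$, let $F$ be the fiber of $X'$ over $x$, and let
$s=\dim\cO_{D,x}$. Then $H_{X'}(x')\leq H_X(x)$ and
$$
H^{(1)}_{\cO_{X',x'}}\leq H^{(s+2)}_{\cO_{F,x'}}\leq H^{(1)}_{\cO_{X,x}} .
$$
\end{theorem}

In (3) one usually assumes that $D$ contains no component of $X$. If it contains
a component through $x$, then $I_D$ is nilpotent near $x$ by normal flatness, and
there is no point $x'$.

\medbreak\noindent
\textbf{Setup A:} $Z$ is an ambient scheme of dimension $d$, and $X\subsetneq Z$ is
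a closed subscheme with ideal $J$. We are given the Hilbert function $\nu$ of a
non-zero local ring, with $H_X\leq\nu$ everywhere. We put $h=\nu^{(1)}$.

We fix $n_0\geq 1$ with two properties. Every value of $H_X$ other than $\nu$
differs from $\nu$ in some degree $<n_0$. Every homogeneous ideal in a polynomial
ring in $d$ variables over a field, whose quotient has Hilbert function $\nu$, is
generated in degrees $<n_0$. For the second property it suffices to consider
initial ideals, and the monomial ideals with a given Hilbert function form an
antichain, which is finite by \cite{Macl}.

\medbreak
Let $\gamma:\cO_{Z,x}\to O$ be an arc and $W=W(k)$. Let $R$ be the completion of
$\cO_{Z,x}\otimes_\bZ W$ at the kernel of the map to $k$. Since $k(x)$ is finite,
$R$ is regular of dimension $d$ and $H_{R/JR}=H_X(x)$. Put $P=R[[t]]$ and
$Q=P/JP$. The kernel $I$ of $P\to O$ is generated by elements $z_1,\dots,z_d$ which
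form, together with $t$, a regular system of parameters of $P$.

For $a\geq 1$ give the $z_i$ weight $a$ and $t$ weight $1$, and let $F^j\subset P$
be generated by the monomials of weight $\geq j$. Then $F^{an}=\fm_a^n$, where
$\fm_a=(I,t^a)$. Let $\Gamma=\bigoplus F^jQ/F^{j+1}Q$, and let $T\in\Gamma_1$ be the
class of $t$. The exact sequence
\begin{equation}\label{exact}
0\to (F^{j+1}Q:t)/F^jQ\to Q/F^jQ\overset{t}{\to}Q/F^{j+1}Q\to
R/(JR+\fm_R^{\lfloor j/a\rfloor+1})\to 0
\end{equation}
shows that
\begin{equation}\label{count}
\dim_k\Gamma_j=H_X(x)^{(1)}(\lfloor j/a\rfloor)-\ell\big((F^{j+1}Q:t)/F^jQ\big)
\leq h(\lfloor j/a\rfloor).
\end{equation}

Let $B_a$ be the $t$-adic completion of $P[I/t^a]$. Then
$B_a/tB_a=k[Y_1,\dots,Y_d]$ with $Y_i=z_i/t^a$. By letting $Y_i$ correspond to the
initial form of $z_i \bmod t$, we identify $\Spec(B_a/tB_a)$ with the tangent space
$T_xZ\otimes k$. Let $X[a]$ be the fiber over $t=0$ of the subscheme of
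$\Spec B_a$ defined by the $t$-saturation of $JB_a$. Its coordinate ring is
$\Gamma/(T-1)$.

For a closed subscheme $V\subset\bA^d_k$, let $\chi(V)(n)$ be the dimension of the
image in $\cO(V)$ of the polynomials of degree $\leq n$. For $V=X[a]$ and
$n=\lfloor j/a\rfloor$ this image is isomorphic to $\Gamma_j$ modulo its
$T$-power torsion.

\begin{lemma}\label{equiv}
In Setup A the following conditions on $(\gamma,a)$ are equivalent.
\begin{itemize}
\item[(i)] $x\in X(\nu)$, and $T$ is not a zero divisor in $\Gamma$.
\item[(ii)] $\chi(X[a])=h$.
\item[(iii)] $(\gamma,a)$ is admissible.
\item[(iv)] The equality \eqref{adm} holds for all $n<n_0$.
\end{itemize}
If they hold, the graded ring of $\cO(X[a])$ for the filtration by degree is
$\gr(R/JR)$. For $a=1$ they hold if and only if $x\in X(\nu)$.
\end{lemma}

\begin{proof}
$T$ is a non-zero divisor if and only if $(F^{j+1}Q:t)=F^jQ$ for all $j$. So
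\eqref{count} gives (i)$\Leftrightarrow$(ii) and
(i)$\Rightarrow$(iii)$\Rightarrow$(iv). Under (i) the graded ring in question is
$\Gamma/T\Gamma$, up to a rescaling of degrees, and the surjection
$\Gamma/T\Gamma\to\gr(R/JR)$ is bijective by \eqref{count}. For $a=1$ we have
$\Gamma=\gr(R/JR)[T]$, whence the last assertion.

Assume (iv). By \eqref{count}, $H_X(x)$ agrees with $\nu$ in degrees $<n_0$, so
$x\in X(\nu)$. Moreover $(F^{j+1}Q:t)=F^jQ$ for $j<an_0$. Choose $f_i\in JR$, of
orders $n_i<n_0$, whose initial forms generate the initial ideal of $JR$. Then
$JR\cap\fm_R^n=\sum_i\fm_R^{n-n_i}f_i$ for all $n$. Write $f_i=\phi_i+tg_i$ with
$\phi_i\in I^{n_i}\subset F^{an_i}$. Then $tg_i\in F^{an_i}+JP$, and hence
$g_i\in F^{an_i-1}+JP$. Thus there are elements
$$
f_i'\in JP\cap F^{an_i}\qquad\text{with}\qquad f_i'\equiv f_i \mod t .
$$
Now let $j$ be arbitrary, and let $tg=\phi-f$ with $\phi\in F^{j+1}$ and $f\in JP$.
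Modulo $t$, the element $f$ has order at least $n=\lceil (j+1)/a\rceil$. Hence
$f=\sum c_if_i'+tf^*$ with $c_i\in I^{n-n_i}$. We have $f^*\in JP$, because $t$ is
not a zero divisor in $Q$. Finally $t(g+f^*)=\phi-\sum c_if'_i$ lies in $F^{j+1}$,
so $g+f^*\in F^j$. This proves (i).
\end{proof}

\section{Permissible blow-ups}

We keep Setup A. Let $Z'\to Z$ be the blow-up in a regular center
$D\subset X(\nu)$, and let $X'$ be the strict transform of $X$. Then
$H_{X'}\leq\nu$. Let $x'\in Z'$ be a closed point over $x\in D$, and let $\gamma$
be an arc through $x'$ with $m=v_\gamma(I_D)<\infty$. We regard $\gamma$ also as
an arc through $x$, and mark the objects attached to $x'$ by a prime.

\begin{lemma}\label{chart}
For $a\geq 1$ there is a homomorphism $B'_a\to B_{a+m}$ of $P$-algebras, and
$I_DB_{a+m}=t^mB_{a+m}$. Modulo $t$ this homomorphism induces a linear map
$$
L:T_xZ\otimes k\longrightarrow T_{x'}Z'\otimes k .
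$$
Up to a non-zero scalar, $L$ is defined over $\Fb\subset k$. Its image is the
tangent space of the fiber of $Z'$ over $x$.
\end{lemma}

\begin{proof}
Choose regular parameters $u_1,\dots,u_d$ of $R$, coming from
$\cO_{Z,x}\otimes W(\Fb)$, such that $I_DR=(u_1,\dots,u_c)$ and such that $R'$ has
the regular parameters
$$
u_i'=u_i/u_1\quad(2\leq i\leq c),\qquad u_i'=u_i\quad(i=1\text{ or }i>c).
$$
Let $\alpha_i\in tW[[t]]$ lift $\gamma(u_i')$, with $\alpha_1$ equal to $t^m$ times
a unit. We may take $z_i'=u_i'-\alpha_i$ for all $i$, and
$$
z_i=u_i-\alpha_iu_1\quad(2\leq i\leq c),\qquad z_i=z_i'\quad(i=1\text{ or }i>c).
$$
In $B_{a+m}$ we have $u_1=\alpha_1+t^{a+m}Y_1=t^m\epsilon$, where $\epsilon$ is a
unit which is constant modulo $t$. So $u_1$ generates $I_DB_{a+m}$, and
$$
z_i'=t^aY_i/\epsilon\quad(2\leq i\leq c),\qquad
z_i'=t^{a+m}Y_i\quad(i=1\text{ or }i>c).
$$
All $u_i'$ lie in $tB_{a+m}$, so we get a map $P'\to B_{a+m}$, and it extends to
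$B_a'$. Since $m\geq 1$, the last formulas give the assertions on $L$.
\end{proof}

\begin{lemma}\label{descend}
If $a\geq 1$ and $(\gamma,a)$ is admissible for $X'$, then $(\gamma,a+m)$ is
admissible for $X$.
\end{lemma}

\begin{proof}
Let $s=d-c$. The fiber $F$ of $X'$ over $x$ is cut out by the $s+1$ elements
$u_1,u_{c+1},\dots,u_d$. As $x'\in X'(\nu)$, Theorem \ref{bennett} (3) gives
$H_{\cO_{X',x'}}=H^{(s+1)}_{\cO_{F,x'}}$. For a local ring $A$ and $u\in\fm_A$, the
analogue of \eqref{exact} for the powers of $\fm_A$ shows that
$H_A\leq H^{(1)}_{A/uA}$. In case of equality, the class of $u$ in $\gr^1A$ is a
non-zero divisor in $\gr A$, with quotient $\gr(A/uA)$. Hence the initial forms of
our $s+1$ elements are a regular sequence on $\gr(R'/J'R')$.

By Lemma \ref{equiv}, the corresponding linear forms $Y_1',Y'_{c+1},\dots,Y_d'$
are then a regular sequence on $\cO(X'[a])$, and the graded ring of the quotient
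has Hilbert function $H_{\cO_{F,x'}}$. The map $k[Y']\to k[Y]$ given by $L$ kills
these $s+1$ variables and adjoins $s+1$ new ones. Therefore
$$
\operatorname{Tor}_1^{k[Y']}(\cO(X'[a]),k[Y])=0,\qquad
\chi(L^{-1}(X'[a]))=H^{(s+2)}_{\cO_{F,x'}}=h .
$$
Let $M$ be the quotient of $B_a'$ by the $t$-saturation of $J'B_a'$. Since $t$ is a
non-zero divisor on $M$, $B_a'$ and $B_{a+m}$, the above Tor group surjects onto the
kernel of $t$ on $M\otimes_{B_a'}B_{a+m}$. So this ring has no $t$-torsion. As $J$
and $J'$ generate the same ideal in $B_{a+m}[1/t]$, we conclude that
$X[a+m]=L^{-1}(X'[a])$. Now apply Lemma \ref{equiv} (ii).
\end{proof}

For a converse we need a sufficiently general arc. Let $x$ be a closed point of an
ambient scheme, with regular parameters $u_1,\dots,u_d$. We call an arc $\gamma$
through $x$ \emph{generic} if the residues of the elements $\gamma(u_i)/t$ are
algebraically independent over $\bF_p$. Then $v_\gamma=\ord_x$. To obtain such an
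arc, localize $\cO_{Z,x}[t,u_1/t,\dots,u_d/t]$ at the prime ideal $(t)$, and embed
the result into a complete discrete valuation ring with uniformizer $t$ and
algebraically closed residue field.

\begin{proposition}\label{near}
In Setup A consider a sequence \eqref{seq}. Let $\fe\subset\cO_{Z_r}$ be the product
of the pull-backs of the ideals $I_{D_i}$. Let $\gamma$ be a generic arc through a
closed point $x_r\in Z_r$, and put $a=1+\ord_{x_r}(\fe)$. Then $x_r\in X_r(\nu)$
if and only if $(\gamma,a)$ is admissible for $X$.
\end{proposition}

\begin{proof}
If $x_r\in X_r(\nu)$, then $(\gamma,1)$ is admissible for $X_r$, and we apply Lemma
\ref{descend} repeatedly.

Conversely, let $(\gamma,a)$ be admissible. Compose the homomorphisms of Lemma
\ref{chart}, starting with the ring $B_1$ at $x_r$ and ending with the ring $B_a$ at
the image of $x_r$ in $Z$. Let $L$ be the composite linear map. Its image $\Lambda$
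is defined over $\Fb$. If $u_1,\dots,u_d$ are regular parameters at $x_r$, the
vector $u/t$ reduces in $B_a/tB_a$ to $c+L(Y)$, where $c\in k^d$ has algebraically
independent coordinates.

Let $C$ be the tangent cone of $X_r$ at $x_r$, taken over $\Fb$; it is empty if
$x_r\notin X_r$. If $f$ has order $n$ at $x_r$ and lies in the ideal of $X_r$, then
$f/t^n$ lies in the $t$-saturation of $JB_a$, because $\fe B_a=t^{a-1}B_a$. Hence
$$
X[a]\subset V:=L^{-1}(C_k-c).
$$
Choose linear coordinates $(U',U'')$ over $\Fb$ with $\Lambda=\{U''=0\}$, and write
$c=(c',c'')$. After an affine change of coordinates, $V$ is the product of the slice
$C_k\cap\{U''=c''\}$ with an affine space of dimension $d-\dim\Lambda$.

Choose monomials $U'^\beta$ which form a basis of the coordinate ring of the slice,
compatibly with the filtration by degree. Then $\chi(V)(n)$ is the number of
products $U'^\beta U''^\alpha$ of degree $\leq n$, with $\alpha$ arbitrary. These
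products are linearly independent in $\cO(C)$. For a relation
$\sum q_\beta(U'')U'^\beta=0$ over $\Fb$ gives $q_\beta(c'')=0$ on the slice, and
therefore $q_\beta=0$. We obtain
$$
h=\chi(X[a])\leq\chi(V)\leq H_{X_r}(x_r)^{(1)}\leq h ,
$$
so that $x_r\in X_r(\nu)$.
\end{proof}

\section{Frames and base change}

\textbf{Setup B:} We are in Setup A with $Z=\Spec\bZ[s]$, where $s=(s_1,\dots,s_N)$.
So $J$ is an ideal of $\bZ[s]$. This setup is kept until the end of section 5.

\begin{definition}
(1) A frame $\Phi=(\cA,\xi,\tau,\sigma)$ consists of a ring $\cA$, not necessarily
noetherian, a regular sequence $\xi,\tau$ in $\cA$, and a vector $\sigma\in\cA^N$. We
put
$$
\overline\cA=\cA/(\xi,\tau),\qquad \fm=(s-\sigma,\xi,\tau)\subset\cA[s],\qquad
G^j(\Phi)=\gr^j_\fm(\cA[s]/J\cA[s]).
$$
(2) A morphism $\Phi\to\Phi'$ is a ring homomorphism $\cA\to\cA'$ with
$\fm\cA'[s]=\fm'$.

\noindent
(3) $\Phi$ is $n$-flat if $G^j(\Phi)$ is a projective $\overline\cA$-module of
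constant rank $h(j)$ for all $j<n$.
\end{definition}

The ring $\gr_\fm\cA[s]$ is a polynomial ring in $N+2$ variables over
$\overline\cA$, and its formation commutes with morphisms of frames. We write
$J_j=J\cA[s]\cap\fm^j$ and $\In^j=J_j/J_{j+1}$, so that $G^j=\gr^j_\fm\cA[s]/\In^j$.
If $G^j$ is projective, then $\In^j$ is a direct summand of $\gr^j_\fm\cA[s]$.

\begin{lemma}\label{basechange}
Let $\Phi$ be $n$-flat. Then $G^n(\Phi)$ is finitely presented, and for every
morphism $\Phi\to\Phi'$ we have $G^j(\Phi')=G^j(\Phi)\otimes\overline{\cA'}$ for
$j\leq n$. In particular $\Phi'$ is $n$-flat.
\end{lemma}

\begin{proof}
It suffices to show, for $j\leq n$, that $J_j$ is finitely generated and
$J'_j=J_j\cA'[s]$. This is clear for $j=0$. Assume it for some $j<n$. The module
$\In^j$ is finite projective over $\overline\cA$, hence finitely presented over
$\cA[s]$. So $J_{j+1}$ is finitely generated.

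An element of $J'_{j+1}$ is the image of some $f\in J_j\otimes\cA'[s]$. Since $\In^j$
is a direct summand, the map $\In^j\otimes\overline{\cA'}\to\gr^j_{\fm'}\cA'[s]$ is
injective. So the class of $f$ in $\In^j\otimes\cA'[s]=\In^j\otimes\overline{\cA'}$
vanishes, and $f$ comes from $J_{j+1}\otimes\cA'[s]$.
\end{proof}

\begin{lemma}\label{bound}
Let $\Phi$ be $n$-flat. Let $\cD$ be either $W(\kappa)$ for a perfect field $\kappa$
of characteristic $p$, or $\kappa[[\Xi]]$ for a field $\kappa$ of characteristic
zero. Let $\cA\to\cD$ be a homomorphism which sends $\xi$ to a uniformizer and $\tau$
to $0$. Then $\dim_\kappa G^n(\Phi)\otimes\kappa\leq h(n)$.
\end{lemma}

\begin{proof}
Let $(R,\fn)$ be the localization of $\cD[s]$ at the maximal ideal $\fm\cD[s]$, and
let $\eta\in Z$ be the image of $\fn$. The map $\cO_{Z,\eta}\to R$ is flat. Its
closed fiber is regular, because prime fields are perfect, and has dimension
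$N+1-\dim\cO_{Z,\eta}=\dim\overline{\{\eta\}}$. So Theorem \ref{bennett} (2) gives
$H_{R/JR}=H_X(\eta)\leq\nu$.

Let $T$ be the initial form of $\tau$, and denote base change to $\kappa$ by a
subscript. Then $\gr_\fn R=(\gr_\fm\cA[s])_\kappa/(T)$. We prove by induction that
$JR\cap\fn^j=J_jR$ for $j\leq n$. If this holds for $j$, then $\gr^j_\fn(R/JR)$ is
the cokernel of $T:G^{j-1}_\kappa\to G^j_\kappa$, and so
\begin{equation}\label{ineq}
\dim G^j_\kappa\leq\nu(j)+h(j-1)=h(j).
\end{equation}
For $j=n$ this is the assertion of the lemma. For $j<n$ we have equality in
\eqref{ineq}, so $T:G^{j-1}_\kappa\to G^j_\kappa$ is injective. Hence the kernel of
$\In^j_\kappa\to\gr^j_\fn R$ is $T\In^{j-1}_\kappa$. Since $\In^j_\kappa=\In^j\otimes R$,
it follows that $J_jR\cap\fn^{j+1}$ is generated by the images of $J_{j+1}$ and
$\tau J_{j-1}$. The second image is zero, which completes the induction.
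\end{proof}

Two kinds of frames arise directly.

The \emph{frame of $(\gamma,a)$}, for an arc $\gamma$, is $(W[[t]],\xi,t^a,\sigma)$.
Here $\xi$ is the Eisenstein polynomial which generates the kernel of
$W[[t]]\to O$, and $\sigma$ lifts $\gamma(s)$. For this frame
$G^j=\fm_a^jQ/\fm_a^{j+1}Q$.

The \emph{split frame} over a ring $B$, given a non-zero divisor $\tau\in B$ and
$\sigma\in B^N$, is $(B[\Xi],\Xi,\tau,\sigma)$.

Put $\lambda_n=\sum_{j<n}h(j)$.

\begin{corollary}\label{length}
Let $\Phi$ be the frame of $(\gamma,a)$, or the split frame over a discrete
valuation ring containing $\bQ$ in which $\tau$ has valuation $a$. Then $\Phi$ is
$n$-flat if and only if
$$
\ell\big(\cA[s]/(J\cA[s]+\fm^j)\big)\geq a\lambda_j\qquad\text{for all }j\leq n .
$$
In particular, $(\gamma,a)$ is admissible if and only if its frame is $n_0$-flat.
\end{corollary}

\begin{proof}
We may assume $a\geq 1$. The ring $\overline\cA$ is local of length $a$, so the
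condition is necessary. Lemma \ref{bound} applies, with the map $W[[t]]\to W$,
$t\mapsto 0$, or with the reduction map $B[\Xi]\to\kappa[[\Xi]]$. So if the condition
holds and $\Phi$ is $j$-flat for some $j<n$, then $G^j$ is generated by $h(j)$
elements and has length at least $ah(j)$. Hence it is free of rank $h(j)$. The last
assertion follows from Lemma \ref{equiv} (iv).
\end{proof}

\section{Proof for affine space, I: the generic fiber and almost all primes}

Let $C=\bZ[\sigma_1,\dots,\sigma_N,\tau]$ be a polynomial ring. A \emph{test point}
is a homomorphism $\varphi:C\to O$ with $\varphi(\tau)\neq 0$ and
$\varphi(\sigma)=\gamma(s)$ for some arc $\gamma$. We call it admissible if
$(\gamma,a)$ is admissible, where $a$ is the valuation of $\varphi(\tau)$. A test
point extends to a map from $C[1/\tau]\otimes\bQ$ to the fraction field of $O$.

For the split frame over $C$ consider the finite $C$-modules
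$M_n=C[\Xi][s]/(J,\fm^n)$ and their Fitting ideals $\ff_n=\Fitt_0(M_n)$. Define
$$
A=\text{the normalization of }\;C\big[\,\tau^{-\lambda_n}\ff_n\;;\;n\leq n_0\,\big].
$$
This is a finitely generated normal subring of $C[1/\tau]$.

\begin{lemma}\label{necessary}
An admissible test point maps $A$ into $O$.
\end{lemma}

\begin{proof}
Decomposing according to the powers of $\Xi$, we get
$M_n\otimes_CO\cong\bigoplus_{j=1}^nN_j$, where
$$
N_j=O[s]\big/\big(J,\,(s-\gamma(s),\varphi(\tau))^j\big).
$$
Now $N_j$ is the cokernel of $\xi:Q/\fm_a^{j-1}Q\to Q/\fm_a^jQ$. Hence
$\ell(N_j)\geq ah(j-1)$, and $\ell(M_n\otimes_C O)\geq a\lambda_n$. The left hand side
is the valuation of $\ff_nO$.
\end{proof}

\begin{lemma}\label{generic}
There is an integer $e\geq 1$ such that the split frame over $A[1/e]$ is
$n_0$-flat.
\end{lemma}

\begin{proof}
The modules $G^j$ are finite and commute with localization, so it suffices to treat
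the split frame over $A_\bQ$. Suppose that it is $n$-flat, with $n<n_0$. Lemma
\ref{bound} applies at every prime ideal of $A_\bQ$ containing $\tau$, so
$\Fitt_{h(n)}(G^n)=(1)$.

Let $\fp\subset A_\bQ$ be a prime of height one containing $\tau$. By the definition
of $A$ and Corollary \ref{length}, the split frame over $(A_\bQ)_\fp$ is $n_0$-flat.
So $\Fitt_{h(n)-1}(G^n)$ vanishes at $\fp$. Since $A$ is normal, $A_\bQ/(\tau)$ has no
embedded primes, and this Fitting ideal is zero. Thus $G^n$ is projective of rank
$h(n)$.
\end{proof}

Lemma \ref{generic} will be used in the following form.

\begin{corollary}\label{lift}
Let $\Phi=(\cA,\xi,\tilde\tau,\tilde\sigma)$ be a frame. If there is a ring
homomorphism $A[1/e]\to\cA$ which sends $\tau,\sigma$ to $\tilde\tau,\tilde\sigma$
modulo $\xi$, then $\Phi$ is $n_0$-flat.
\end{corollary}

\begin{proof}
Sending $\Xi$ to $\xi$ gives a morphism from the split frame over $A[1/e]$ to
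$\Phi$. Apply Lemma \ref{basechange}.
\end{proof}

\begin{proposition}\label{good}
After replacing $e$ by a multiple, a test point whose residue characteristic does
not divide $e$ is admissible if and only if it maps $A$ into $O$.
\end{proposition}

\begin{proof}
By \cite{H1} there is a projective resolution of $\Spec A_\bQ$ which is an
isomorphism over the smooth open set $\tau\neq 0$. For suitable $e$ it extends to a
projective morphism $\widetilde Y\to\Spec A[1/e]$ with $\widetilde Y$ smooth over
$\bZ[1/e]$. A test point $A[1/e]\to O$ lifts to an $O$-point of $\widetilde Y$ by
properness, and this lifts to a $W[[t]]$-point by smoothness. We obtain a lift
$A[1/e]\to W[[t]]$ of the test point. Modulo $\xi$ it sends $\tau$ to $t^a$ times a
unit, and this unit does not affect $\fm$. So the test point is admissible by
Corollaries \ref{lift} and \ref{length}. The converse is Lemma \ref{necessary}.
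\end{proof}

\section{Proof for affine space, II: the remaining primes}

Fix a prime $p$ and an algebraic closure $\Omega$ of the fraction field of $A$. For
a finitely generated $A$-subalgebra $B\subset\Omega$, let $B^+$ be its integral
closure in $\Omega$, and let $S_B$ be the $p$-adic completion of $B^+$. We use two
known results.

\medbreak\noindent
\textbf{(P1)} (\cite{BMS}, section 3.2.) For a perfectoid ring $S$, Fontaine's map
$\theta:W(S^\flat)\to S$ is surjective, and its kernel is generated by a non-zero
divisor $\xi$. This is functorial in $S$, and generators are sent to generators. For
a perfect field $\kappa$ of characteristic $p$, the map $\theta$ is
$W(\kappa)\to\kappa$.

The ring $S_B$ is $p$-torsion free and perfectoid by \cite{BMS}, Lemma 3.10, because
$B^+$ is normal and contains all $p$-th roots of its elements.

\medbreak\noindent
\textbf{(P2)} (Bhatt and Lurie; \cite{Bh}, Theorem 1.11.) Let $Y\to\Spec B$ be a
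proper morphism of $p$-torsion free noetherian schemes. Then there is a finite cover
$Y'\to Y$ such that $R\Gamma(Y,\cO/p)\to R\Gamma(Y',\cO/p)$ factors through
$H^0(Y',\cO)/p$.

Let $Y\to\Spec B$ be proper and birational, with $Y$ integral, and let $Y^+$ be the
normalization of $Y$ in $\Omega$. Passing to the limit over the finite covers of $Y$,
we get $R\Gamma(Y^+,\cO/p)=B^+/p$. By d\'evissage the same holds modulo $p^n$. So for
a finite affine cover $Y=\bigcup\Spec B_i$, with intersections $\Spec B_{ij}$, the
sequence
\begin{equation}\label{sheaf}
0\longrightarrow S_B\longrightarrow\prod_iS_{B_i}\longrightarrow\prod_{i,j}S_{B_{ij}}
\end{equation}
is exact.

\begin{lemma}\label{divide}
(1) $\tau$ is not a zero divisor in $S_B$.

(2) If $c\in S_B$ lies in $\tau S_{B_i}[1/p]$ for all $i$, then
$c\in\tau S_B[1/p]$.
\end{lemma}

\begin{proof}
(1): We may assume that $B$ is normal. Choose $m$ such that $\tau$ divides $p^m$ at
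the finitely many primes of height one of $B$ which contain $p$. By going down, the
same $m$ works in every finite normal extension of $B$. So for $f\in B^+$ and
$n\geq m$, the relation $\tau f\in p^nB^+$ implies $f\in p^{n-m}B^+$. The claim
follows by completion.

(2): Write $p^mc=\tau f_i$ with $f_i\in S_{B_i}$ and a common $m$. By (1) the $f_i$
agree in the rings $S_{B_{ij}}$. By \eqref{sheaf} they come from an element
$f\in S_B$, and $p^mc=\tau f$.
\end{proof}

Choose a compatible system $\tau^\flat$ of $p$-power roots of $\tau$ in $\Omega$. By
(P1) and Lemma \ref{divide} (1) we have a frame
$$
\Phi_B=(W(S_B^\flat),\,\xi,\,[\tau^\flat],\,\tilde\sigma),
$$
where $\tilde\sigma$ is any lift of $\sigma$. Its ring $\overline\cA$ is $S_B/(\tau)$.
An inclusion $B\subset B'$ gives a morphism $\Phi_B\to\Phi_{B'}$.

\begin{lemma}\label{torsion}
Suppose that $\Phi_B$ is $n$-flat, with $n<n_0$. Then
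$\Fitt_{h(n)}(G^n(\Phi_B))=(1)$, and the ideal
$$
\fc=\Fitt_{h(n)-1}(G^n(\Phi_B))\subset S_B/(\tau)
$$
is finitely generated and killed by a power of $p$.
\end{lemma}

\begin{proof}
$G^n(\Phi_B)$ is finitely presented by Lemma \ref{basechange}, so $\fc$ is finitely
generated. A maximal ideal of $S_B$ contains $p$, and its residue field $\kappa$ is
perfect. If it contains $\tau$, the map $W(S_B^\flat)\to W(\kappa)$ sends $\xi$ to a
uniformizer and $[\tau^\flat]$ to $0$. So Lemma \ref{bound} gives the first
assertion.

By \cite{H1} there is a projective birational morphism $Y\to\Spec B$, with $Y$
integral and $Y_\bQ$ smooth. Let $\Spec B_i$ be a member of a finite affine cover of
$Y$, and let $\cA_i$ be the $\xi$-adic completion of $W(S_{B_i}^\flat)[1/p]$. Then
$\xi$ is a non-zero divisor in $\cA_i$, and $\cA_i/(\xi)=S_{B_i}[1/p]$. So $\cA_i$
underlies a frame $\Phi_i$, which receives a morphism from $\Phi_B$.

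Since $B_i\otimes\bQ$ is smooth over $\bQ$, the map $B_i\otimes\bQ\to\cA_i/(\xi)$
lifts to $\cA_i$. By Corollary \ref{lift}, $\Phi_i$ is $n_0$-flat. By Lemma
\ref{basechange}, $\fc$ therefore vanishes in $S_{B_i}[1/p]/(\tau)$. We conclude by
Lemma \ref{divide} (2).
\end{proof}

Let $\varphi:A\to O$ be a test point of residue characteristic $p$. Let
$\overline K$ be an algebraic closure of the fraction field of $O$, let $\overline O$
be its ring of integers, and let $V$ be the completion of $\overline O$. By an
\emph{extension} of $\varphi$ we mean a homomorphism
$\overline\varphi:A^+[1/p]\to\overline K$ which extends $\varphi$.

The perfectoid ring $V$ gives a frame $\Phi_V$, formed from $W(V^\flat)$, $\xi$ and
lifts of $\varphi(\tau)$ and $\varphi(\sigma)$. Consider the usual map
$W[[t]]\to W(V^\flat)$, $t\mapsto[t^\flat]$, where $t^\flat$ is a system of $p$-power
roots of the uniformizer. It sends the Eisenstein polynomial to a generator of
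$\ker\theta$ (\cite{BMS}, Remark 3.11). So it is a morphism from the frame of
$(\gamma,a)$ to $\Phi_V$. Since $V$ is faithfully flat over $O$, Lemma
\ref{basechange} shows by induction on $n$ that one of these frames is $n$-flat if
and only if the other is. By Corollary \ref{length},
\begin{equation}\label{test}
\varphi\text{ is admissible}\quad\Longleftrightarrow\quad\Phi_V\text{ is $n_0$-flat}.
\end{equation}
If $B\subset A^+[1/p]$ and $\overline\varphi(B)\subset\overline O$, then
$\overline\varphi$ induces a map $S_B\to V$ and a morphism $\Phi_B\to\Phi_V$.

\begin{proposition}\label{bad}
There is a finite subset $\mathcal H_p\subset A[1/p]$ such that a test point
$\varphi:A\to O$ of residue characteristic $p$ is admissible if and only if
$\varphi(\mathcal H_p)\subset O$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We construct finitely generated $A$-subalgebras
$$
A=B^{(0)}\subset B^{(1)}\subset\cdots\subset B^{(n_0)}\subset A^+[1/p]
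$$
with the following properties.
\begin{itemize}
\item[(a)] $\Phi_{B^{(n)}}$ is $n$-flat.
\item[(b)] $\overline\varphi(B^{(n)})\subset\overline O$ for every extension
$\overline\varphi$ of every admissible $\varphi$.
\end{itemize}
For $n=0$ there is nothing to prove. Suppose that $B=B^{(n)}$ has been found, with
$n<n_0$. Let $c_1,\dots,c_l\in S_B$ represent generators of the ideal $\fc$ of Lemma
\ref{torsion}. For some $m$ we have $p^mc_i\in\tau S_B$. Since $S_B=B^++p^mS_B$, we
can write
\begin{equation}\label{approx}
c_i=\tau(\beta_i+f_i)\qquad\text{with }\beta_i\in p^{-m}B^+,\quad f_i\in S_B .
\end{equation}
Put $B^{(n+1)}=B[\beta_1,\dots,\beta_l]$. As $S_{B^{(n+1)}}$ has no $p$-torsion,
\eqref{approx} shows that $\fc$ vanishes in $S_{B^{(n+1)}}/(\tau)$. By Lemmas
\ref{basechange} and \ref{torsion}, the finitely presented module
$G^n(\Phi_{B^{(n+1)}})$ is projective of rank $h(n)$. This is (a).

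If $\varphi$ is admissible, then $\fc$ vanishes in $V/(\varphi(\tau))$, by
\eqref{test} and Lemma \ref{basechange}. As $\varphi(\tau)\neq 0$, equation
\eqref{approx} gives $\overline\varphi(\beta_i)\in V\cap\overline K=\overline O$.
This is (b).

\textbf{Step 2.} Write $B^{(n_0)}=A[\beta_1,\dots,\beta_q]$. Let $\mathcal H_p$ be
the set of coefficients of the minimal polynomials $P_i$ of the $\beta_i$ over the
fraction field of $A$. Since $A[1/p]$ is normal, we have
$\mathcal H_p\subset A[1/p]$ and $A[1/p][\beta_i]\cong A[1/p][U]/(P_i)$. Hence every
root of $\varphi(P_i)$ in $\overline K$ equals $\overline\varphi(\beta_i)$ for some
extension $\overline\varphi$.

If $\varphi$ is admissible, all these roots are integral by (b), and so
$\varphi(\mathcal H_p)\subset O$. Conversely, if $\varphi(\mathcal H_p)\subset O$,
then any extension of $\varphi$ maps $B^{(n_0)}$ into $\overline O$. By (a) and Lemma
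\ref{basechange} the frame $\Phi_V$ is then $n_0$-flat, and $\varphi$ is admissible
by \eqref{test}.
\end{proof}

\begin{corollary}\label{affine}
In Setup B there is a pair $(\fa,b)$ on $Z$ such that $(\gamma,a)$ is admissible if
and only if $v_\gamma(\fa)\geq ab$.
\end{corollary}

\begin{proof}
Let $\mathcal H\subset\bQ[\sigma][\tau,\tau^{-1}]$ consist of finitely many
generators of $A$ and of the sets $\mathcal H_p$ for $p\mid e$. If $\varphi(A)\subset O$
and the residue characteristic is not $p$, then $\varphi(\mathcal H_p)\subset O$
holds automatically. So by Lemma \ref{necessary} and Propositions \ref{good} and
\ref{bad}, a test point is admissible if and only if $\varphi(\mathcal H)\subset O$.

Admissibility does not change if $\varphi(\tau)$ is multiplied by a unit. The residue
field of $O$ is infinite, so Vandermonde's determinant shows that the criterion
remains true if each element of $\mathcal H$ is replaced by its homogeneous
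components with respect to $\tau$. These have the form $g_i(\sigma)\tau^{-b_i}$.

All test points with $\varphi(\tau)=1$ are admissible. Hence $g_i$ takes integral
values on $W(\Fb)^N$ for every $p$, and so $g_i$ has coefficients in $\bZ$. The
components with $b_i\leq 0$ can therefore be omitted. Let $b$ be a common multiple of
the remaining $b_i$, and let $\fa$ be generated by the elements $g_i(s)^{b/b_i}$.
\end{proof}

\section{Gluing, and proofs of the main theorems}

Let $X\subset Z$ and $\nu$ be as in Theorem \ref{thm1}. By Theorem \ref{bennett} (1)
the set $Z^\circ$ of points with $H_X\leq\nu$ is open. It contains the closed set
$X(\nu)$, and on $Z^\circ$ we are in Setup A.

\begin{lemma}\label{unique}
Let $(\fa,b)$ and $(\fa',b)$ both satisfy the equivalence in Theorem \ref{thm2} on
an open subset $U\subset Z$. Then $\fa$ and $\fa'$ have the same integral closure,
and their zero set is $X(\nu)\cap U$.
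\end{lemma}

\begin{proof}
Let $\gamma$ be an arc. After a ramified extension of $O$, the numbers
$v_\gamma(\fa)$ and $v_\gamma(\fa')$ are divisible by $b$ or infinite. So they are
equal, and they vanish if $\gamma$ passes through a point outside $X(\nu)$. At points
of $X(\nu)$ they do not vanish, because $(\gamma,1)$ is admissible there.

Now consider the normalized blow-up of $\fa\fa'(\fa+\fa')$. If the pull-backs of
$\fa$ and $\fa'$ differ, there is a closed point at which one of them is contained
in the product of the other with the maximal ideal. A discrete valuation of the
function field centered at that point yields an arc with
$v_\gamma(\fa)\neq v_\gamma(\fa')$. So the pull-backs agree, and hence so do the
integral closures.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm2} }
Cover $Z^\circ$ by finitely many affine open sets $U$, and embed each of them as a
closed subscheme in some $\bA^N_\bZ$. For an arc on $U$, the ring $Q$ and the ideal
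$\fm_aQ$ are the same whether we take $U$ or $\bA^N_\bZ$ as the ambient scheme of
$X\cap U$. So the pair of Corollary \ref{affine} restricts to a pair on $U$ with the
required property.

This property is preserved if $(\fa,b)$ is replaced by $(\fa^m,mb)$, or if $\fa$ is
replaced by its integral closure. So we may assume that all these pairs have the same
$b$ and integrally closed ideals. By Lemma \ref{unique} the ideals glue with each
other and with the unit ideal on $Z-X(\nu)$. The same lemma gives the uniqueness.
\hfill$\square$

\medbreak\noindent\textbf{Proof of Theorem \ref{thm1} }
Let $\bE=(\fa,b)$ be any pair as in Theorem \ref{thm2}. We argue by induction on $r$.
By the induction hypothesis $D_i\subset\Sing(\bE_i)$ for $i<r$. So $\bE_r$ is
defined, and it equals $(\fe^{-b}\fa,b)$ with $\fe$ as in Proposition \ref{near}.

Both $\Sing(\bE_r)$ and $X_r(\nu)$ lie over $X(\nu)$, so we may replace $Z$ by
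$Z^\circ$. Both sets are closed, so it suffices to compare their closed points. Let
$\gamma$ be a generic arc through a closed point $x_r\in Z_r$, and let
$a=1+\ord_{x_r}(\fe)$. By Theorem \ref{thm2} and Proposition \ref{near},
$$
x_r\in\Sing(\bE_r)\;\Longleftrightarrow\;v_\gamma(\fa)\geq ab
\;\Longleftrightarrow\;(\gamma,a)\text{ is admissible}
\;\Longleftrightarrow\;x_r\in X_r(\nu).
$$

Next we determine the order of $\fa$ at a closed point $x\in X(\nu)$. Let
$\mu=\ord_x(J)$. For $n<\mu$ the number $h(n)$ is the rank of
$\fm_a^n/\fm_a^{n+1}$ over $P/\fm_a$. So if $(\gamma,a)$ is admissible and $\gamma$
passes through $x$, then $JP\subset\fm_a^\mu$, and therefore $v_\gamma(J)\geq a\mu$.
Using ramified extensions of $O$, we get $v_\gamma(\fa)/b\leq v_\gamma(J)/\mu$ for all
arcs through $x$. For a generic arc this says $\ord_x(\fa)\leq b$. By the
semi-continuity of the order, $\fa$ has order exactly $b$ on $X(\nu)=\Sing(\bE)$. It
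is trivial elsewhere by Lemma \ref{unique}.

Finally let $Z^*\to Z$ be smooth of relative dimension $m$, and put
$X^*=X\times_ZZ^*$. By Theorem \ref{bennett} (2), $X^*(\nu^{(m)})$ is the preimage of
$X(\nu)$. Let $\gamma^*$ be an arc on $Z^*$ with image $\gamma$ on $Z$. We can write
$P^*=P[[w_1,\dots,w_m]]$ with $I^*=(I,w_1,\dots,w_m)$. So $\Gamma^*$ is a polynomial
ring over $\Gamma$. By Lemma \ref{equiv} (i), $(\gamma^*,a)$ is admissible if and
only if $(\gamma,a)$ is. Thus the pull-back of $\bE$ satisfies Theorem \ref{thm2}
for $X^*$ and $\nu^{(m)}$, and the preceding arguments apply to it.
\hfill$\square$

\end{document}
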